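# Poisson Statistics for the Spectrum of Heisenberg Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Laplacian on the three-dimensional Heisenberg manifold. Apart from a negligible toral part, its eigenvalues are $\alpha k^2+k(2j+1)$, where $\alpha>0$ parametrises the metric. The Berry–Tabor conjecture predicts Poisson local statistics for generic integrable systems, but for Laplacians in a finite-dimensional family only correlations of bounded order have been determined. We prove that for almost every $\alpha$ the distinct eigenvalues near a random energy in $[0,T]$ converge to a Poisson process, with error $O(\log\log T/\log T)$. The level spacing distribution is exponential, whether or not the eigenvalues are weighted by their multiplicities. The results also hold almost everywhere with respect to a large class of fractal measures.

## 1 Introduction

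Let $H$ be $\mathbb R^3$ with the product $(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy')$, and let $M=\mathbb Z^3\backslash H$. For $\alpha>0$ the operator
$$\Delta_\alpha=-\frac1{2\pi}\left(\partial_x^2+(\partial_y+x\partial_z)^2\right)-\frac{\alpha}{4\pi^2}\,\partial_z^2$$
is the Laplacian of a left-invariant metric on the closed manifold $M$. Its spectrum consists of the numbers $2\pi(a^2+b^2)$, one for each $(a,b)\in\mathbb Z^2$, and of
$$\lambda_{k,j}=\alpha k^2+k(2j+1),\qquad k\ge1,\ j\ge0, \tag{1.1}$$
with multiplicity $2k$, see [7]. We call the distinct eigenvalues *levels* and denote their set by $\Sigma_\alpha$. For $\alpha$ outside a countable set, the numbers (1.1) differ from each other and from the toral eigenvalues. Then
$$\#\left(\Sigma_\alpha\cap[0,T]\right)=\rho T+O(T),\qquad \rho=\rho(T)=\tfrac14\log T. \tag{1.2}$$

The geodesic flow on $M$ is completely integrable [3], and the degeneracy $2k$ is present for every left-invariant metric. Berry and Tabor [2] conjectured that, once such systematic degeneracies are removed, the levels of a generic integrable system are locally distributed like a Poisson process. The closest rigorous results concern flat tori and related lattice point problems.

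- *Pair correlation.* It is Poissonian for almost every flat 2-torus (Sarnak [15]). Under Diophantine conditions it is Poissonian for 2-tori (Eskin, Margulis and Mozes [6]), for tori with flux (Marklof [11]) and for three-dimensional boxes (Kim, Marklof and Welsh [8]).
- *Higher correlations.* VanderKam [17] treats the $m$-point correlation of generic tori of dimension at least $2m$. Aistleitner, Blomer and Radziwiłł [1] obtain the triple correlation of 2-tori on average.
- *The Poisson law.* Sinai [16] and Major [10] prove it for lattice points in a thin strip along a random curve, drawn from an infinite-dimensional ensemble.

These results do not determine the spacing distribution of any Laplacian, and [8] reports that the conjecture has not been completely proved in any example. In this paper we prove it for $\Delta_\alpha$, for almost every $\alpha$. Write $\varepsilon_T=\log\log T/\log T$.

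**Theorem 1.1.** *For Lebesgue almost every $\alpha>0$ the following holds. For all $m\geq1$, all disjoint intervals $I_1,\dots,I_m\subset[-A,A]$ and all integers $n_1,\dots,n_m\ge0$,*
$$\frac1T\operatorname{meas}\left\{E\in[0,T]:\ \#\left(\Sigma_\alpha\cap(E+\rho^{-1}I_i)\right)=n_i\ \text{ for all } i\right\}=\prod_{i=1}^m\frac{|I_i|^{n_i}}{n_i!}e^{-|I_i|}+O_{\alpha,m,A}(\varepsilon_T)$$
*as $T\to\infty$.*

For $\lambda\in\Sigma_\alpha$, let $\lambda^+$ be the next level and let $\operatorname{mult}(\lambda)$ be the multiplicity of $\lambda$.

**Theorem 1.2.** *For Lebesgue almost every $\alpha>0$ and every $s>0$,*
$$\frac{\#\{\lambda\le T:\ \rho(\lambda^+-\lambda)>s\}}{\#\{\lambda\le T\}}=e^{-s}+O_{\alpha,s}\!\left(\varepsilon_T^{1/2}\right) \tag{1.3}$$
*and*
$$\frac{\sum_{\lambda\le T,\ \rho(\lambda^+-\lambda)>s}\operatorname{mult}(\lambda)}{\sum_{\lambda\le T}\operatorname{mult}(\lambda)}=e^{-s}+O_{\alpha,s}(\varepsilon_T) \tag{1.4}$$
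*as $T\to\infty$, where $\lambda$ runs over $\Sigma_\alpha$.*

Earlier work on the fluctuations of this spectrum, starting with Petridis and Toth [13], concerns the remainder in Weyl's law. We are not aware of previous results at the scale of the mean spacing.

**Remark 1.3.** Adding or deleting $O(T)$ levels changes the probabilities in Theorem 1.1 by $O(1/\log T)$. Hence Theorem 1.1 and (1.3) do not depend on the toral part of the spectrum. By [7], they therefore apply to every compact three-dimensional Heisenberg manifold whose parameter $\alpha$ avoids the same null set. They also apply to $-\partial_x^2-(x^2+\alpha)\partial_y^2$ on the strip $\mathbb R\times(0,\pi)$ with Dirichlet conditions. This system has two degrees of freedom, and its spectrum (1.1) is simple for irrational $\alpha$.

We prove a more general statement. Write $B(x,r)=[x-r,x+r]$. We call a compactly supported probability measure $\nu$ on $(0,\infty)$ *decaying* if there are $C>0$ and $0<\beta\le1$ such that
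$$\nu\left(B(x,r)\cap B(y,\epsilon r)\right)\le C\epsilon^\beta\,\nu(B(x,r)) \tag{1.5}$$
for all $x\in\operatorname{supp}\nu$, $y\in\mathbb R$ and $0<r,\epsilon\le1$. This is the absolute decay condition of Kleinbock, Lindenstrauss and Weiss [9]. It holds for every Ahlfors regular measure of positive dimension, such as Lebesgue measure on an interval or the natural measure on a translate of the middle-third Cantor set.

**Theorem 1.4.** *Let $\nu$ be decaying. Then the conclusions of Theorems 1.1 and 1.2 hold for $\nu$-almost every $\alpha$.*

To prove it, we group the levels according to the dyadic block $K\le k<2K$. There are $\asymp\log T$ blocks, and they contribute almost equally to (1.2). As $\alpha$ varies, the levels of a block move with speed $\asymp K^2$. Hence there is a range of $\alpha$ on which one block moves a great deal while all much lower blocks are nearly frozen. On that range the counting functions of the moving block are almost orthogonal in the variable $E$, so few of them can correlate with a given function of the lower blocks. This gives independence of all orders from second moments alone (Proposition 5.1).

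Freezing the slow variables is the classical way to treat lacunary sums. Separation of scales also underlies the Poisson laws of Rudnick and Zaharescu [14] for lacunary sequences and of Dolgopyat and Fayad [5] for small denominators. We divide the dependence into a short-range and a long-range part as in Chen's method [4].

**Remark 1.5.** An exceptional set is unavoidable. If $\alpha$ is rational there are only $O(T)$ levels up to $T$, so the probability that $(E,E+1/\rho]$ contains no level tends to $1$. For fixed $T$ this probability is continuous in $\alpha$. Its upper limit therefore equals $1$ on a dense $G_\delta$ set of $\alpha$.

## 2 Preliminaries

Set $\mathrm e(x)=e^{2\pi ix}$, and for real $x$ let $\|x\|$ be the distance from $x$ to $\mathbb Z$. A *dyadic* number is one of $1,2,4,\dots$, and $k\sim K$ means $K\le k<2K$.

### 2.1 Diophantine parameters

Fix a decaying measure $\nu$ and put $\kappa=3/\beta$. By (1.5), $\nu(B(y,\epsilon))\ll\epsilon^\beta$ for all $y$. Thus $\nu$ has no atoms, and $\nu\{\alpha:\|n\alpha\|<n^{-\kappa}\}\ll n^{1-\kappa\beta}=n^{-2}$. By the Borel–Cantelli lemma, $\nu$-almost every $\alpha$ belongs, for some $c>0$, to
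$$\mathcal D=\{\alpha\in\operatorname{supp}\nu:\ \|n\alpha\|\ge cn^{-\kappa}\ \text{ for all } n\ge1\}.$$
It is therefore enough to fix $c$ and consider $\alpha\in\mathcal D$. Implied constants may depend on $\nu$, on $c$ and on the integer $m$ below.

Let $L$ be a large integer and $X=e^L$. For a function $F$ of the energy we write
$$\langle F\rangle=\frac1X\int_0^XF(E)\,\mathrm dE,\qquad \|F\|_2=\langle|F|^2\rangle^{1/2}.$$
Let $K_1$ be the least dyadic number such that $\alpha K_1^2\ge 2X$ for all $\alpha\in\operatorname{supp}\nu$. Then $K_1\asymp X^{1/2}$, and every $\lambda_{k,j}\le 2X$ has $k<K_1$. From now on, $K$ and $K'$ denote dyadic numbers not exceeding $K_1$.

### 2.2 Ladders and test functions

For $k\ge1$ we extend (1.1) to the *ladder*
$$\Lambda_k=\alpha k^2+k+2k\mathbb Z.$$
Its points above $\alpha k^2$ are levels, and we call the others *spurious*. Let $\Lambda_0$ be the set of toral levels. It does not depend on $\alpha$, and it has $O(X)$ elements in $[0,2X]$. For integrable $f$ supported in $[-1,1]$ and $0\le k<2K_1$ we therefore have
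$$\Big\langle\sum_{\lambda\in\Lambda_k}|f(\lambda-E)|\Big\rangle\ll\frac1{k+1}\int_{\mathbb R}|f|. \tag{2.1}$$

Let $\mathcal F_m$ be the set of functions $f=\sum_{i=1}^m(1-z_i)\mathbf 1_{J_i}$, where $z_i\in\mathbb C$, $|z_i|\le1$, and the $J_i\subset[-\frac14,\frac14]$ are disjoint intervals. With $\hat f(t)=\int f(u)\mathrm e(-tu)\,\mathrm du$, every $f\in\mathcal F_m$ satisfies
$$|1-f|\le1,\qquad \int|f(u+t)-f(u)|\,\mathrm du\ll|t|,\qquad |\hat f(t)|\ll\min\{1,|t|^{-1}\}. \tag{2.2}$$

For $f,g\in\mathcal F_m$ and an interval of integers $\mathcal K\subset[K,2K)$, define
$$\Pi^g_K(E)=\prod_{0\le l<K}\ \prod_{\lambda\in\Lambda_l}\big(1-g(\lambda-E)\big),\qquad Y^f_{\mathcal K}(E)=\sum_{k\in\mathcal K}\sum_{\lambda\in\Lambda_k}f(\lambda-E),$$
and
$$S^f_{\mathcal K}=Y^f_{\mathcal K}-\sigma(\mathcal K)\int f,\qquad\text{where}\quad\sigma(\mathcal K)=\sum_{k\in\mathcal K}\frac1{2k}.$$
Note that $|\Pi^g_K|\le1$. We will often use the inequality
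$$\Big|\prod w_i-\prod w_i'\Big|\le\sum|w_i-w_i'|\qquad(|w_i|,|w_i'|\le1). \tag{2.3}$$

### 2.3 Fourier expansion of a block

The contribution of $\Lambda_k$ to $Y^f_{\mathcal K}$ has period $2k$, and its Fourier series is
$$\frac1{2k}\sum_{b\in\mathbb Z}\hat f\!\left(\frac b{2k}\right)\mathrm e\!\left(\frac{b(\alpha k^2+k-E)}{2k}\right).$$
For $b\ne0$ write $b/k=a/q$ in lowest terms, and put $k=qr$. We obtain, with convergence in $L^2$,
$$S^f_{\mathcal K}(E)=\sum_{1\le q<2K}\ \sum_{\substack{a\ne0\\(a,q)=1}}\hat f\!\left(\frac a{2q}\right)W_\alpha(a,q)\,\mathrm e\!\left(-\frac{aE}{2q}\right), \tag{2.4}$$
where
$$W_\alpha(a,q)=\sum_{r:\,qr\in\mathcal K}\frac1{2qr}\,\mathrm e\!\left(\tfrac12aq\alpha r^2+\tfrac12ar\right)$$
is a weighted quadratic Weyl sum.

If the real frequencies $t$ are $\delta$-separated, then
$$\int_0^X\Big|\sum_t c_t\,\mathrm e(tE)\Big|^2\mathrm dE\le(X+\delta^{-1})\sum_t|c_t|^2,$$
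see Montgomery and Vaughan [12]. The frequencies in (2.4) are $(8K^2)^{-1}$-separated and $K^2\ll X$. Hence, for any coefficients indexed as in (2.4),
$$\Big\|\sum_{q,a}c_{a,q}\,\mathrm e\!\left(-\frac{aE}{2q}\right)\Big\|_2^2\ll\sum_{q,a}|c_{a,q}|^2. \tag{2.5}$$
For $V\ge1$ we have the elementary bounds
$$|W_\alpha(a,q)|\le\frac1q,\qquad\sum_{a\ne0}\left|\hat f\!\left(\frac a{2q}\right)\right|^2\ll q,\qquad\sum_{|a|>Vq}\left|\hat f\!\left(\frac a{2q}\right)\right|^2\ll\frac qV. \tag{2.6}$$
In particular,
$$\|S^f_{\mathcal K}\|_2\ll L^{1/2}. \tag{2.7}$$

## 3 Close pairs of levels

For neighbouring blocks we only need an upper bound for the number of close pairs. It holds for every $\alpha\in\mathcal D$.

**Lemma 3.1.** *Let $\alpha\in\mathcal D$, $G\ge2$ and $L^{-1}\le h\le\frac12$. Suppose that $K/G\le K'\le K$ and $K\ge(LG)^{100\kappa^2}$. Then the number of quadruples $(k,l,\lambda,\lambda')$ with*
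$$k\sim K,\quad l\sim K',\quad k\ne l,\quad \lambda\in\Lambda_k,\quad\lambda'\in\Lambda_l,\quad|\lambda|\le2X,\quad|\lambda-\lambda'|\le h$$
*is $O(hX)$.*

*Proof.* Fix $k,l$ and write $d=(k,l)$, $k=dr$, $l=dr'$. The differences $\lambda-\lambda'$ lie in $\alpha d^2(r^2-r'^2)+d\mathbb Z$. A close pair can therefore exist only if
$$\|\alpha d(r^2-r'^2)\|\le h/d. \tag{3.1}$$
The differences also lie in a single coset of $2\mathbb Z$, so at most one value has modulus at most $h$. This value determines $\lambda$ modulo $2kl/d$. Since $KK'\ll X$, there are $O(Xd/(KK'))$ close pairs for the given $k,l$.

Let $N_d$ be the number of positive integers $r\le2K/d$ and $r'\le2K'/d$, with $r\ne r'$, that satisfy (3.1). It suffices to show that
$$\sum_d dN_d\ll hKK'.$$
Let $D_0$ be the least dyadic number with $D_0\ge(GL^5)^{2\kappa}$.

For $d<D_0$ we fix $r'$ and apply Lemma A.3 with $P=K/d$ and $\eta=h/d$. This gives
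$$\sum_{d<D_0}dN_d\ll K'\sum_{d<D_0}\left(\frac{hK}{d^2}+dL^{1/2}K^{1-\frac1{4\kappa}}\right)\ll KK'\left(h+D_0^2L^{1/2}K^{-\frac1{4\kappa}}\right).$$
This is $O(hKK')$, because $D_0^2\ll(LG)^{20\kappa}$ and $K^{1/(4\kappa)}\ge(LG)^{25\kappa}$.

Now let $d\sim D$, where $D_0\le D\le 2K$ is dyadic. The positive integer $n=d\,|r-r'|\,(r+r')$ is at most $4K^2/D$, and it satisfies $\|n\alpha\|\le1/D$. Each $n$ arises at most $2d_3(n)$ times, where $d_3$ is the ternary divisor function. By Lemma A.1,
$$\sum_{d\sim D}dN_d\ll K^2L^4D^{-\frac1{2\kappa}}\le KK'\,GL^4D^{-\frac1{2\kappa}}.$$
The sum over $D\ge D_0$ is $O(KK'/L)$, and $1/L\le h$. ∎

## 4 Small and large denominators

Fix $f\in\mathcal F_m$, an interval $\mathcal K\subset[K,2K)$ and $R\ge1$. We split (2.4) as
$$S^f_{\mathcal K}=S^\flat_\alpha+S^\sharp_\alpha,$$
where $S^\flat_\alpha$ contains the terms with $q\le K/R$. The first part is small for each $\alpha\in\mathcal D$. The second part is almost orthogonal to any fixed bounded function, for most $\alpha$.

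### 4.1 Small denominators

**Lemma 4.1.** *For $\alpha\in\mathcal D$ we have $\|S^\flat_\alpha\|_2\ll L^{5/2}R^{-1/(16\kappa)}$.*

*Proof.* We may assume $R\le K$. Put $V=R^{1/(8\kappa)}$. Let $Q\le K/R$ be dyadic and put $P=K/Q\ge R$.

For $q\sim Q$, the variable $r$ in $W_\alpha(a,q)$ runs over an interval contained in $[1,2P]$. The weights $1/(2qr)$ are decreasing and at most $1/(2K)$. Partial summation and Lemma A.2 give
$$|W_\alpha(a,q)|^2\ll K^{-2}\left(P^{3/2}+P\,\#\{1\le u\le2P:\ \|uaq\alpha\|\le R^{-1/2}\}\right).$$
We sum over $q\sim Q$ and $0<|a|\le Vq$. The product $u|a|q$ is at most $8VPQ^2$, whose logarithm is $O(L)$. By Lemma A.1 the sum is
$$\ll VP^{-1/2}+VL^4R^{-\frac1{4\kappa}}\ll L^4R^{-\frac1{8\kappa}}.$$
By (2.6), the terms with $q\sim Q$ and $|a|>Vq$ contribute $O(1/V)$ to the sum of the squared coefficients. There are $O(L)$ values of $Q$, and the lemma follows from (2.5). ∎

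### 4.2 Large denominators

**Lemma 4.2.** *Let $\nu_0$ be a probability measure on an interval of length at most $1$. Suppose that $\nu_0(B(y,K^{-2}))\le\theta\le1$ for all $y$. If $\Phi$ is a measurable function of $E$ that does not depend on $\alpha$, and $|\Phi|\le1$, then*
$$\int\left|\langle\Phi\,S^\sharp_\alpha\rangle\right|\mathrm d\nu_0(\alpha)\ll L^2R^{1/2}\theta^{1/8}.$$

*Proof.* Multiplying $\nu_0$ by a suitable function of modulus one, we find a complex measure $\tau$ with $|\tau|=\nu_0$ such that the left-hand side equals
$$\Big\langle\Phi\int S^\sharp_\alpha\,\mathrm d\tau(\alpha)\Big\rangle\le\Big\|\int S^\sharp_\alpha\,\mathrm d\tau(\alpha)\Big\|_2.$$
By (2.5) and (2.6), the series (2.4) converges in $L^2$ uniformly in $\alpha$, so we may integrate it term by term. Put
$$\check\tau(b)=\int\mathrm e(b\alpha/2)\,\mathrm d\tau(\alpha),\qquad V=\theta^{-1/4},\qquad N=\lceil4VK^2\rceil.$$
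The hypothesis forces $\theta\gg K^{-2}$, so $\log N\ll L$.

If $q>K/R$, then $W_\alpha(a,q)$ has fewer than $2R$ terms. By the Cauchy–Schwarz inequality,
$$\left|\int W_\alpha(a,q)\,\mathrm d\tau\right|^2\ll\frac R{K^2}\sum_{1\le r<2K/q}|\check\tau(aqr^2)|^2.$$
For $0<|a|\le Vq$, the integer $b=aqr^2$ satisfies $0<|b|\le N$, and each $b$ arises at most $d_3(|b|)$ times. We bound the terms with $|a|>Vq$ by (2.6). Then (2.5) gives
$$\Big\|\int S^\sharp_\alpha\,\mathrm d\tau\Big\|_2^2\ll\frac R{K^2}\sum_{0<|b|\le N}d_3(|b|)\,|\check\tau(b)|^2+\frac LV. \tag{4.1}$$

The Fejér kernel $F_{2N}(t)=\sum_{|b|\le2N}\left(1-\frac{|b|}{2N}\right)\mathrm e(bt)$ satisfies $0\le F_{2N}(t)\ll N/(1+N^2t^2)$ for $|t|\le\frac12$. Every interval of length $1/N$ has $\nu_0$-measure at most $\theta$. Therefore
$$\sum_{|b|\le N}|\check\tau(b)|^2\le2\iint F_{2N}\!\left(\frac{\alpha-\alpha'}2\right)\mathrm d\nu_0(\alpha)\,\mathrm d\nu_0(\alpha')\ll N\theta.$$
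Since $|\check\tau|\le1$, the Cauchy–Schwarz inequality and (A.2) show that the sum in (4.1) is $O(NL^4\theta^{1/2})$. Hence (4.1) is
$$\ll RVL^4\theta^{1/2}+L/V\ll RL^4\theta^{1/4},$$
and we take square roots. ∎

## 5 Independence of distant blocks

We now combine Lemmata 4.1 and 4.2. The product $\Pi^g_{K/G}$ below is never expanded. We use only that it is bounded and varies slowly with $\alpha$.

**Proposition 5.1.** *Fix $m\ge1$. There is $B\geq1$ with the following property. Let $G=G(L)$ be the least dyadic number with $G\ge L^B$. Then for $\nu$-almost every $\alpha\in\mathcal D$ and all sufficiently large $L$,*
$$\left|\left\langle\mathbf 1_J\,\Pi^g_{K/G}\,S^f_{\mathcal K}\right\rangle\right|\le L^{-10} \tag{5.1}$$
*for all $f,g\in\mathcal F_m$, all $G\le K\le K_1$, and all intervals $\mathcal K\subset[K,2K)$ and $J\subset[0,X]$.*

*Proof.* We first fix the data $f,g,K,\mathcal K,J$. Let $Z(\alpha)$ be the left-hand side of (5.1), and write $\Pi_\alpha$ for $\Pi^g_{K/G}$.

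Put $\delta=G/K^2\le1/G$. Choose a maximal $\delta$-separated set $\{\alpha_i\}\subset\operatorname{supp}\nu$. The intervals $B_i=B(\alpha_i,\delta)$ cover $\operatorname{supp}\nu$, and each point lies in at most three of them.

When $\alpha$ moves from $\alpha_i$ to another point of $B_i$, the ladder $\Lambda_l$ is translated by at most $\delta l^2$, and $\Lambda_0$ does not move. Using (2.3), the second bound in (2.2) and the period $2l$, we get
$$\|\Pi_\alpha-\Pi_{\alpha_i}\|_2^2\le2\langle|\Pi_\alpha-\Pi_{\alpha_i}|\rangle\ll\sum_{1\le l<K/G}\frac{\delta l^2}{l}\ll\frac1G.$$
Together with (2.7) and Lemma 4.1, this shows that for $\alpha\in B_i\cap\mathcal D$
$$Z(\alpha)\le\left|\langle\mathbf 1_J\Pi_{\alpha_i}S^\sharp_\alpha\rangle\right|+O\!\left(L^{5/2}R^{-\frac1{16\kappa}}+L^{1/2}G^{-1/2}\right).$$

By (1.5), the normalised restriction of $\nu$ to $B_i$ satisfies the hypothesis of Lemma 4.2 with $\theta\ll G^{-\beta}$. We apply that lemma with $\Phi=\mathbf 1_J\Pi_{\alpha_i}$, multiply by $\nu(B_i)$ and sum over $i$. Taking $R=G^{\beta/8}$, we obtain
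$$\int_{\mathcal D}Z\,\mathrm d\nu\ll L^3G^{-\frac{\beta}{128\kappa}}, \tag{5.2}$$
uniformly in the data.

We next reduce to few choices of data. Let $\epsilon=L^{-24}$. By (2.1), (2.3) and (2.7), each of the following changes alters $Z(\alpha)$ by $O(L\epsilon^{1/2})=O(L^{-11})$:

- replacing $f$ or $g$ by an element of $\mathcal F_m$ within distance $\epsilon$ in $L^1(\mathbb R)$;
- adding to or removing from $\mathcal K$ at most $\epsilon K$ integers;
- moving the endpoints of $J$ by at most $\epsilon X$.

The set $\mathcal F_m\subset L^1(\mathbb R)$ is a Lipschitz image of a bounded subset of $\mathbb R^{4m}$, so it has an $\epsilon$-net with $O(\epsilon^{-4m})$ elements. For each of the $O(L)$ values of $K$, it is enough to consider $O(\epsilon^{-2})$ intervals $\mathcal K$ and $O(\epsilon^{-2})$ intervals $J$. Thus, for large $L$, (5.1) follows once $Z(\alpha)\le L^{-11}$ holds for $O(L^{192m+97})$ choices of data, which do not depend on $\alpha$.

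By (5.2) and Markov's inequality, this fails on a subset of $\mathcal D$ of measure
$$O\!\left(L^{192m+111}\,G^{-\frac{\beta}{128\kappa}}\right).$$
For $B$ large in terms of $m$ and $\beta$, this is $O(L^{-2})$. The Borel–Cantelli lemma completes the proof. ∎

## 6 Proof of the main theorems

We prove Theorem 1.4. Theorems 1.1 and 1.2 follow by exhausting $(0,\infty)$ with compact intervals.

Fix $\alpha\in\mathcal D$ for which the conclusion of Proposition 5.1 holds for every $m$, and for which the sets $\Lambda_k$, $k\ge0$, are disjoint. The last condition excludes only countably many $\alpha$. Given $T$, put $L=\lceil\log T\rceil$, so that $T\le X<eT$ and $\varepsilon_T\asymp\log L/L$.

### 6.1 The generating function

**Lemma 6.1.** *Fix $m$ and $C\ge1$. For all $g\in\mathcal F_m$ supported in $[-C/L,C/L]$, all intervals $J\subset[0,X]$ and all $K\le K_1$,*
$$\langle\mathbf 1_J\Pi^g_K\rangle=\frac{|J|}X\exp\left(-\frac{\log K}2\int g\right)+O_C(\varepsilon_T) \tag{6.1}$$
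*as $T\to\infty$.*

*Proof.* Put $h=C/L$ and $p_K=\langle\mathbf 1_J\Pi^g_K\rangle$. Let $G$ be as in Proposition 5.1, and let $K_0$ be the least dyadic number with $K_0\ge(LG)^{100\kappa^2}$. Then $\log K_0\ll\log L$. By (2.1) and (2.3), for $K\le K_0$ both $p_K$ and the main term of (6.1) equal $|J|/X+O(\varepsilon_T)$.

Now let $K_0\le K<K_1$, and write $Y=Y^g_{[K,2K)}$. Let $U_K(E)$ be the number of points of $\bigcup_{k\sim K}\Lambda_k$ within distance $h$ of $E$. Distinct points of one ladder are at least $2$ apart. Hence (2.1) and Lemma 3.1, applied with $2h$, give
$$\langle U_{K'}\rangle\ll h,\qquad\langle U_K(U_K-1)\rangle\ll h^2,\qquad\langle U_KU_{K'}\rangle\ll h^2 \tag{6.2}$$
for $K/G\le K'<K$.

If $|1-g_i|\le1$ for all $i$, then (2.3) gives
$$\Big|\prod_i(1-g_i)-1+\sum_i g_i\Big|=\Big|\sum_i g_i\Big(1-\prod_{i'<i}(1-g_{i'})\Big)\Big|\le\sum_{i'<i}|g_ig_{i'}|.$$
From this and from (2.3) we deduce the pointwise estimates
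$$\Pi^g_{2K}=\Pi^g_K(1-Y)+O\big(U_K(U_K-1)\big),\qquad|\Pi^g_K-\Pi^g_{K/G}|\le2\sum_{K/G\le K'<K}U_{K'}. \tag{6.3}$$
Since $|Y|\le2U_K$, (6.2) and (6.3) yield
$$p_{2K}=p_K-\langle\mathbf 1_J\Pi^g_{K/G}Y\rangle+O(h^2\log G),\qquad p_{K/G}=p_K+O(h\log G).$$
By Proposition 5.1,
$$\langle\mathbf 1_J\Pi^g_{K/G}Y\rangle=p_{K/G}\,\sigma([K,2K))\int g+O(L^{-10}).$$
Finally, $\sigma([K,2K))=\frac12\log2+O(1/K)$ and $\int|g|\ll h$. We arrive at
$$p_{2K}=p_K\exp\left(-\frac{\log2}2\int g\right)+O\!\left(\frac{\log L}{L^2}\right).$$
The exponential has modulus at most $1$, because $\operatorname{Re}g\ge0$. Iterating $O(L)$ times from $K_0$ gives (6.1). ∎

### 6.2 Distinct levels

We first prove the estimate in Theorem 1.1. For $|z_i|=1$, put
$$g(u)=\sum_i(1-z_i)\mathbf 1_{I_i}(\rho u),$$
and let $\xi_i(E)=\#(\Sigma_\alpha\cap(E+\rho^{-1}I_i))$. For $E\in[0,T]$ we have $\prod_iz_i^{\xi_i(E)}=\Pi^g_{K_1}(E)$, unless $E$ is within $A/\rho$ of a spurious point of some $\Lambda_k$ with $k<K_1$.

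The number of such points above $-1$ is $O\left(\sum_{k<K_1}k\right)=O(X)$. The exceptional $E$ therefore have measure $O(X/L)$. Since $\frac12\log K_1=\rho+O(1)$, Lemma 6.1 with $J=[0,T]$ gives
$$\frac1T\int_0^T\prod_{i=1}^mz_i^{\xi_i(E)}\,\mathrm dE=\prod_{i=1}^me^{(z_i-1)|I_i|}+O(\varepsilon_T),$$
uniformly in $z_1,\dots,z_m$ and in the intervals $I_i\subset[-A,A]$. We multiply by $\prod_i z_i^{-n_i}$ and integrate over the torus $|z_1|=\dots=|z_m|=1$. This gives the estimate in Theorem 1.1.

To deduce (1.3), put $s_\lambda=\rho(\lambda^+-\lambda)$. The gaps $\lambda^+-\lambda$ are bounded, because of the ladder $\Lambda_1$. Hence the proportion of $E\in[0,T]$ for which $(E,E+t/\rho]$ contains no level is
$$\frac1{\rho T}\sum_{\lambda\le T}(s_\lambda-t)_++O(1/T).$$
We have just shown that this equals $e^{-t}+O(\varepsilon_T)$, uniformly for $0\le t\le s+1$. For $0<\eta<\min\{s,1\}$ and every real $x$,
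$$\frac{(x-s)_+-(x-s-\eta)_+}\eta\le\mathbf 1_{x>s}\le\frac{(x-s+\eta)_+-(x-s)_+}\eta.$$
Therefore
$$\frac1{\rho T}\,\#\{\lambda\le T:\ s_\lambda>s\}=e^{-s}+O(\eta+\varepsilon_T/\eta).$$
Taking $\eta=\varepsilon_T^{1/2}$ and using (1.2), we obtain (1.3). ∎

### 6.3 Levels with multiplicity

By Weyl's law, the denominator of (1.4) is $\asymp X^{3/2}$. We may therefore discard any set of eigenvalues of total multiplicity $O(\varepsilon_TX^{3/2})$. We use Proposition 5.1 and Lemma 6.1 with $m=1$.

Let $K_2\asymp K_1/L$ be dyadic. The toral eigenvalues up to $T$, and the $\lambda_{k,j}\le T$ with $k<K_2$, have total multiplicity $O(X^{3/2}/L)$. So we consider only $k\sim K$ with $K_2\le K<K_1$.

Call a point $\lambda\in\Lambda_k$ *clear* if $(\lambda,\lambda+s/\rho]$ contains no point of $\bigcup_{0\le l<K/G}\Lambda_l$. If $\lambda$ is a level, then the spurious points of those ladders lie below $\lambda$. Hence $s_\lambda>s$ implies that $\lambda$ is clear.

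Conversely, suppose that a level $\lambda\le T$ is clear and $s_\lambda\le s$. Then $\lambda$ is within $s/\rho$ of a point of some $\Lambda_l$ with $l\ne k$ and $K/G\le l<K_1$. We apply Lemma 3.1 to each of the $O(\log L)$ blocks of such $l$, with $GK_1/K_2$ in place of $G$ and with the two blocks exchanged when necessary. It shows that there are $O(\varepsilon_TX)$ such $\lambda$ for each $K$. Their total multiplicity is $O(\varepsilon_TX^{3/2})$. It therefore suffices to count clear levels.

Split $[K,2K)$ into $O(L)$ intervals $\mathcal K$, each with at most $K/L$ elements, so that $\sigma(\mathcal K)\le1/L$. Fix one of them and let $k_0=\min\mathcal K$. We may assume that $\alpha k_0^2\le T$, since otherwise $\mathcal K$ gives no level up to $T$. Put $J=[\alpha k_0^2,T]$.

For $k\in\mathcal K$, the set $\Lambda_k\cap J$ consists of the levels $\lambda_{k,j}\le T$ and of $O(K/L)$ spurious points. Weighted by $2k$ and summed over all $k$ and $K$, the spurious points contribute $O(X^{3/2}/L)$, so we may include them.

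Let $\mathcal N$ be the number of points of $\bigcup_{k\in\mathcal K}\Lambda_k$ in $J$, and let $\mathcal C$ be the number of these that are clear. Then
$$\mathcal N=\sigma(\mathcal K)|J|+O(K).$$
Put $\eta=L^{-3}$ and
$$f=\mathbf 1_{[0,\eta]},\qquad g_-=\mathbf 1_{(\eta,\,s/\rho]},\qquad g_+=\mathbf 1_{(0,\,s/\rho+\eta]}.$$
If $f(\lambda-E)=1$, then
$$\Pi^{g_+}_{K/G}(E)\le\mathbf 1_{\{\lambda\text{ is clear}\}}\le\Pi^{g_-}_{K/G}(E).$$
Each ladder has at most one point within $\eta$ of each endpoint of $J$. Hence
$$\frac X\eta\left\langle\mathbf 1_J\Pi^{g_+}_{K/G}Y^f_{\mathcal K}\right\rangle-O(K)\le\mathcal C\le\frac X\eta\left\langle\mathbf 1_J\Pi^{g_-}_{K/G}Y^f_{\mathcal K}\right\rangle+O(K).$$
We have $\frac12\log(K/G)=\rho+O(\log L)$ and $\int g_\pm=s/\rho\pm\eta$. Proposition 5.1 and Lemma 6.1 now give
$$\frac X\eta\left\langle\mathbf 1_J\Pi^{g_\pm}_{K/G}Y^f_{\mathcal K}\right\rangle=\sigma(\mathcal K)\left(e^{-s}|J|+O(\varepsilon_TX)\right)+O(XL^{-7}).$$
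Thus $\mathcal C=e^{-s}\mathcal N+O(\varepsilon_TX/L)$.

On $\mathcal K$ the multiplicity is $2k_0+O(K/L)$, and $\mathcal N\ll X/L$. The weighted number of clear points therefore differs from $e^{-s}$ times the weighted number of all points by $O(\varepsilon_TKX/L)$. Summing over the $O(L)$ intervals $\mathcal K$, and then over $K$, we get a total error $O(\varepsilon_TX^{3/2})$. This proves (1.4) and completes the proof of Theorem 1.4. ∎

### 6.4 Final discussion on the scope of the results

1. The exceptional set in Proposition 5.1 is not described by a Diophantine condition. We do not obtain Theorem 1.1 for any particular metric, such as the standard one $\alpha=2\pi$.
2. Theorem 1.1 gives convergence in distribution. We do not prove convergence of the correlation functions of all orders, which would require control of rare large clusters inside a single block.
3. The proof needs the speeds $\partial\lambda/\partial\alpha$ to be spread over unboundedly many scales. For a flat 2-torus almost all levels have comparable speeds, so the spacing distribution of flat tori is not covered by this argument.

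## A Bounds for quadratic Weyl sums

We collect the standard estimates used in Sections 3 and 4. Throughout, $\alpha\in\mathcal D$ and $0<\eta\le1$.

If two distinct integers $n,n'\ge0$ satisfy $\|n\alpha\|,\|n'\alpha\|\le\eta$, then $|n-n'|\ge(c/2\eta)^{1/\kappa}$. Since $n=0$ is one such integer,
$$\#\{1\le n\le N:\ \|n\alpha\|\le\eta\}\ll N\eta^{1/\kappa}. \tag{A.1}$$
We also use the classical bound
$$\sum_{n\le N}d_3(n)^2\ll N(\log N)^8\qquad(N\ge2). \tag{A.2}$$

**Lemma A.1.** *For $N\ge2$,*
$$\sum_{\substack{1\le n\le N\\ \|n\alpha\|\le\eta}}d_3(n)\ll N(\log N)^4\,\eta^{\frac1{2\kappa}}.$$

*Proof.* Combine (A.1) and (A.2) using the Cauchy–Schwarz inequality. ∎

**Lemma A.2.** *Let $P\ge1$, let $\vartheta,\gamma\in\mathbb R$, and let $\mathcal I\subset[1,2P]$ be an interval of integers. Then*
$$\Big|\sum_{r\in\mathcal I}\mathrm e\!\left(\tfrac12\vartheta r^2+\gamma r\right)\Big|^2\ll P^{3/2}+P\,\#\{1\le u\le2P:\ \|u\vartheta\|\le P^{-1/2}\}.$$

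*Proof.* Expand the square and let $u$ be the difference of the two variables. Summing the resulting geometric series bounds the left-hand side by a constant times
$$P+\sum_{1\le u\le2P}\min\{P,\|u\vartheta\|^{-1}\}.$$
Each $u$ with $\|u\vartheta\|>P^{-1/2}$ contributes at most $P^{1/2}$. ∎

**Lemma A.3.** *For every integer $d\ge1$, every $P\ge1$ and every $\gamma\in\mathbb R$,*
$$\#\{1\le r\le2P:\ \|\alpha dr^2+\gamma\|\le\eta\}\ll\eta P+(d/\eta)^{1/2}P^{1-\frac1{4\kappa}}.$$

*Proof.* We majorise the condition by a multiple of a Fejér kernel of order $\asymp1/\eta$. The count is then
$$\ll\eta P+\eta\sum_{1\le b\le1/\eta}\Big|\sum_{1\le r\le2P}\mathrm e(bd\alpha r^2)\Big|.$$
Apply Lemma A.2 with $\vartheta=2bd\alpha$, and then (A.1) with $N=4bdP$ and with $P^{-1/2}$ in place of $\eta$. The square of the inner sum is $O\left(bdP^{2-1/(2\kappa)}\right)$, and the lemma follows. ∎
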